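# The converse of Manakov's theorem: integrable geodesic flows on $SO(n)$, Stiefel varieties and flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the metrics with integrable geodesic flow among the diagonal left-invariant metrics on $SO(n)$, the diagonal invariant metrics on Stiefel varieties, and all invariant metrics on real, complex and quaternionic flag manifolds. A complete set of real-analytic integrals exists if and only if the metric is assembled from Manakov metrics and one exceptional family with four blocks. In that case the flow is Liouville integrable by integrals polynomial in momenta. No genericity or algebraic integrability is assumed, and sub-Riemannian structures are included. In particular, the Euler equations on $so(4)$ with a diagonal Hamiltonian have a fourth rational integral only in the Manakov and product cases. The Kähler–Einstein metric on a complex flag manifold with at least four blocks is not analytically integrable.

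*MSC:* 37J35, 37J30, 53D25, 70E40. *Keywords:* Manakov top; Liouville and noncommutative integrability; Stiefel varieties; flag manifolds; monodromy.

## 1. Introduction

Let $G$ be $SO(n)$, $U(n)$ or $Sp(n)$, so that $\mathfrak g$ consists of the skew-Hermitian matrices over $\mathbb K=\mathbb R,\mathbb C$ or $\mathbb H$. A partition $n=k_1+\dots+k_r$, $r\ge2$, divides $x\in\mathfrak g$ into blocks $x_{ij}$. It gives the decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak v$ into the block-diagonal and off-diagonal parts. Let $K\subset G$ be a closed group of block-diagonal matrices with Lie algebra $\mathfrak k$, and let $Q=G/K$. On $T^*Q\cong G\times_K\mathfrak v$ consider the Hamiltonian
$$H_\lambda=\frac12\sum_{1\le i<j\le r}\lambda_{ij}\,|x_{ij}|^2,\qquad \lambda_{ij}=\lambda_{ji}\in\mathbb R. \tag{1.1}$$
For positive $\lambda_{ij}$ these Hamiltonians describe:

- the diagonal left-invariant metrics on $SO(n)$, that is, the generalized $n$-dimensional rigid body (all $k_i=1$);
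- the diagonal $SO(n)$-invariant metrics on the Stiefel variety $V_{n,r-1}$ ($k_1=\dots=k_{r-1}=1$);
- all invariant metrics on the flag manifolds $O(n)/\prod O(k_i)$, $U(n)/\prod U(k_i)$ and $Sp(n)/\prod Sp(k_i)$.

Allowing some $\lambda_{ij}$ to vanish, we also obtain sub-Riemannian flows.

The basic integrable case was found by Manakov [Ma]:
$$\lambda_{ij}=\frac{\beta_i-\beta_j}{\alpha_i-\alpha_j}. \tag{1.2}$$
Completeness of the Manakov integrals was proved for $SO(n)$ in [MF], for complex flag manifolds in [BJ, MP], and for real flag manifolds and Stiefel varieties in [DGJ1, DGJ2, My]. Further examples come from chains of subalgebras [T]. Recently Jovanović [J] showed that every $SO(n)$-invariant metric on $V_{n,2}$ is integrable, also in the presence of a contact magnetic field. He observed that the proof does not extend to higher rank, where the Manakov metrics remain integrable. This leaves the question of which metrics are integrable.

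Adler and van Moerbeke [AM] ($n=4$) and Haine [H] ($n\ge5$) proved that, under nondegeneracy assumptions on the $\lambda_{ij}$, condition (1.2) is necessary for *algebraic* complete integrability on $SO(n)$. That property is much stronger than the existence of integrals. For Liouville integrability on $so(4)$, necessary conditions and partial results were obtained in [V, MPS, LYZ]. As far as we know, the answer was not known even in this case.

In this paper we give the answer for all spaces $Q$ and all $\lambda$ (Theorem 1, Section 2). The obstructions come from the Euler equations on $so(4)$ (Theorem 2, Section 4.1) and on $so(5)$ (Theorem 3, Section 4.2). We derive them by a version of the monodromy method of Ziglin [Z] and Morales-Ruiz and Ramis [MR], developed in Section 3. In Section 5 we determine all $\lambda$ that pass these tests. In Section 6 we prove that all of them are Liouville integrable (Theorem 4), by adapting the argument of Laumon [L] and Ginzburg [Gi] for the global nilpotent cone. This covers the exceptional family with blocks of arbitrary size, and gives a uniform proof of the completeness results quoted above.

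Integrals that are only $C^\infty$, and non-diagonal metrics on $SO(n)$ and on Stiefel varieties, are not considered here.

## 2. Manakov metrics and the classification theorem

### 2.1. Invariant flows on $T^*Q$

We use the scalar product $\langle x,y\rangle=-\frac12\operatorname{Re}\operatorname{tr}xy$ and set $(\Lambda x)_{ij}=\lambda_{ij}x_{ij}$. The equations of motion are
$$\dot x=[x,\Lambda x],\qquad \dot g=g\,\Lambda x ,$$
and the momentum mapping $\Phi=gxg^{-1}$ is conserved. The $G$-invariant functions on $T^*Q$ are the $K$-invariant functions on $\mathfrak v$, with the bracket $\{f,h\}=-\langle x,[\nabla f,\nabla h]\rangle$.

A set of integrals is *complete* if the common kernel of their differentials is isotropic on an open dense set. This is noncommutative integrability, and it includes Liouville integrability.

The complexification of $T^*Q$ is the smooth irreducible affine variety $X=G^{\mathbb C}\times_{K^{\mathbb C}}\mathfrak v^{\mathbb C}$. Here $G^{\mathbb C}\subset GL_N(\mathbb C)$, with $N=2n$ for $\mathbb K=\mathbb H$ and $N=n$ otherwise. Up to a constant factor, the symplectic form $\omega$ lifts to $d\operatorname{tr}(xg^{-1}dg)$.

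On a conjugacy class $\mathcal O=\{\gamma x_0\gamma^{-1}\}\subset\mathfrak{gl}_N$ we have the Kirillov–Kostant form $\omega_{\mathcal O}=d\operatorname{tr}(x_0\gamma^{-1}d\gamma)$. Along any submanifold on which $x$ stays in $\mathcal O$, replacing $\gamma$ by $g\gamma$ gives
$$d\operatorname{tr}(xg^{-1}dg)=\Phi^*\omega_{\mathcal O}-x^*\omega_{\mathcal O}. \tag{2.1}$$

Choose $m$ of the $r$ blocks and one basis vector in each. The real skew-symmetric matrices on the span of these vectors form a $\Lambda$-invariant subalgebra $so(m)\subset\mathfrak v$. On it we obtain the Euler equations
$$\dot M_{ij}=\sum_k(\lambda_{jk}-\lambda_{ik})M_{ik}M_{kj}. \tag{2.2}$$

### 2.2. Admissible patterns

We call the collection $\lambda=(\lambda_{ij})$ a *pattern* on the set $I=\{1,\dots,r\}$. A subset $J\subset I$ is a *module* if, for each $i\notin J$, the number $\lambda_{ij}$ does not depend on $j\in J$.

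Triples of numbers are multiplied componentwise. For a triple $f$ put $\hat f=(f_2f_3,f_3f_1,f_1f_2)$ and $V(f)=\det(1,f,f^2)$. We shall often use
$$\det(1,f,h)=\sum_{cyc}(f_3-f_2)h_1,\qquad \sum_i\frac{h_i}{\prod_{j\ne i}(f_i-f_j)}=\frac{\det(1,f,h)}{V(f)}. \tag{2.3}$$
For a quadruple of indices, labelled $1,2,3,4$, set $p=(\lambda_{23},\lambda_{13},\lambda_{12})$, $q=(\lambda_{14},\lambda_{24},\lambda_{34})$ and
$$\mathcal M=\det(1,p+q,pq)=\det(1,p,pq+\hat q)=\det(1,q,pq+\hat p). \tag{2.4}$$
Relabelling changes at most the sign of $\mathcal M$. The quadruple is of *Manakov type* if $\mathcal M=0$. It is of *product type* if $p=q$ and $p_1,p_2,p_3$ are distinct. If $p=q$ has a repeated entry, then $\mathcal M=2V(p)=0$.

A *splitting* of a pattern is a partition $I=I_1\sqcup\dots\sqcup I_l$, $l\ge2$, together with distinct real numbers $\alpha_s$ and real numbers $\beta_s$ such that
$$\lambda_{ij}=\frac{\beta_s-\beta_t}{\alpha_s-\alpha_t}\qquad(i\in I_s,\ j\in I_t,\ s\ne t).$$
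*Admissible* patterns are defined recursively. A pattern is admissible if one of the following holds:

- $I$ has one element;
- $I$ is a quadruple of product type;
- there is a splitting such that the restrictions to all parts $I_s$ are admissible.

**Theorem 1.** *For every space $Q$ as above and every real pattern $\lambda$, the following are equivalent.*

1. *The flow of $H_\lambda$ has a complete set of real-analytic integrals on $T^*Q$.*
2. *The flow of $H_\lambda$ is Liouville integrable by integrals polynomial in momenta.*
3. *Every quadruple is of Manakov or product type, and every quadruple of product type is a module.*
4. *The pattern $\lambda$ is admissible.*

The implication (2)⇒(1) is obvious. We prove (1)⇒(3) and (3)⇒(4) in Sections 3–5, and (4)⇒(2) in Section 6.

For $r\le3$ condition (3) is empty, in agreement with the result of [J] for $V_{n,2}$. In general it depends neither on $\mathbb K$ nor on the sizes of the blocks.

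**Corollary 1.** *If the $\lambda_{ij}$, $i<j$, are pairwise distinct, the flow is analytically integrable if and only if $\lambda$ has the Manakov form (1.2) with distinct $\alpha_i$.*

*Proof.* There are no product quadruples, and each part of a splitting has one element. ∎

**Corollary 2.** *An invariant Kähler metric on $U(n)/U(k_1)\times\dots\times U(k_r)$, in particular a Kähler–Einstein metric, has an analytically integrable geodesic flow if and only if $r\le3$.*

*Proof.* These metrics have $\lambda_{ij}=1/|c_i-c_j|$ with distinct $c_i$. For $c_1<c_2<c_3<c_4$ we have $\lambda_{23}\neq\lambda_{14}$ and
$$\mathcal M=\pm2(c_2-c_1)(c_3-c_2)(c_4-c_3)\prod_{1\le i<j\le4}\lambda_{ij}\ne0. \qquad ∎$$

## 3. Zariski closures of trajectories

For a polynomial vector field, let $\delta(y)$ be the dimension of the Zariski closure of the complex trajectory through $y$.

### 3.1. Passing to subalgebras

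**Lemma 1.** *Assume condition (1) of Theorem 1. Then, for any choice of $m$ blocks, the system (2.2) satisfies*
$$\delta(M)\le\tfrac12\dim\big(SO(m,\mathbb C)\cdot M\big)\qquad\text{for all } M\in so(m,\mathbb C).$$

*Proof.* **Algebraic integrals.** Expand the given integrals in the momenta near the zero section. The homogeneous terms are again integrals. By the Peter–Weyl theorem, each term is a $C^\infty$ limit of $G$-finite integrals of the same degree, and these are regular functions on $X$. So near the zero section the differentials of the given integrals lie in the span of the differentials of regular integrals.

Let $F=(F_1,\dots,F_d)$ be a maximal algebraically independent family of regular integrals, and let $X^\circ$ be the set where their differentials are independent. The level sets of $F$ are isotropic on an open subset of $T^*Q$, hence throughout $X^\circ$.

**Every trajectory lies in an isotropic subvariety.** Given $y\in X$, choose a smooth irreducible curve $C$, a point $0\in C$ with local parameter $s$, and a morphism $s\mapsto y_s$ with $y_0=y$ and $y_s\in X^\circ$ for $s\ne0$. Let $W$ be the component of the smooth variety
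$$\{(s,y')\in (C\setminus 0)\times X^\circ : F(y')=F(y_s)\}$$
that contains the points $(s,y_s)$, and let $\overline W$ be its closure in $C\times X$. The Hamiltonian vector field is tangent to $W$. Therefore it preserves the fibre $\overline W_0$, which contains $y$.

On $W$ we have $\omega\wedge ds=0$. On the normalization of $\overline W$, near a general point of a component of $\{s=0\}$, we can write $s=u^k$ for a local coordinate $u$. Then $\omega\wedge du=0$, so $\omega$ vanishes on this component. Thus $\overline W_0$ is isotropic, and so is each of its subvarieties [CG, Proposition 1.3.30].

**Conclusion.** Let $Z$ be the closure of a trajectory $(g(t),M(t))$ in $SO(m,\mathbb C)\times so(m,\mathbb C)$. We have shown that $d\operatorname{tr}(Mg^{-1}dg)$ vanishes on $Z$. Since $\Phi$ is constant on $Z$, formula (2.1) shows that the projection of $Z$ is isotropic in an adjoint orbit of $SO(m,\mathbb C)$. ∎

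### 3.2. Variational equations

The function $\delta$ is semicontinuous: *if $\delta\le D$ on a nonempty Zariski open subset of an irreducible variety $S$, then $\delta\le D$ on $S$.*

Indeed, let $\mathcal X$ be the vector field, and let $f$ run over the monomials of degree at most $d$. The rank $h_d(y)$ of the matrix $(\mathcal X^jf(y))_{j\ge0,\,f}$ is the Hilbert function of the closure of the trajectory through $y$. At a very general point $y^*\in S$ all these ranks are maximal. Hence $h_d(y)\le h_d(y^*)=O(d^D)$ for every $y\in S$.

**Lemma 2.** *Let $\mathfrak a\subset so(m,\mathbb C)$ be a linear subspace invariant under (2.2), and let $\Gamma\subset\mathfrak a$ be an algebraic phase curve. Let $M_s$ be a rational curve with $M_0\in\Gamma$ and $\delta(M_s)\le D$ for all $s$. Let $\eta$ be the class of $\frac{d}{ds}M_s|_{s=0}$ modulo $\mathfrak a$. Then the orbit of $\eta$ under the monodromy group of the normal variational equation along $\Gamma$ has Zariski closure of dimension at most $D-1$.*

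*Proof.* Write $M=M'+sM''$, with $M'\in\mathfrak a$ and $M''$ in a fixed complement. Then (2.2) becomes a polynomial vector field in $(M',M'',s)$ with $\dot s=0$. At $s=0$ it consists of (2.2) on $\mathfrak a$ and the normal variational equation. By semicontinuity, the closure of the trajectory through $(M_0,\eta,0)$ has dimension at most $D$. This closure is irreducible and dominates $\Gamma$, and its fibre over $M_0$ contains the monodromy orbit of $\eta$. ∎

We need two facts about linear equations. In what follows $e_1,e_2,e_3$ are distinct complex numbers.

**Lemma 3.** *Let $R_1,R_2,R_3$ be operators on a plane $E$, each with eigenvalues $0$ and $\frac12$. Assume that $R_1+R_2+R_3$ has no eigenvalue in $\frac12\mathbb Z$. Let $f$ be an $E$-valued rational function with no finite poles other than the $e_j$. Then either the equation*
$$\frac{d\psi}{dz}=\sum_j\frac{R_j\psi}{z-e_j}+f(z)$$
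*has a rational solution, or the Zariski closure $\mathcal G$ of its affine monodromy group contains all translations.*

*Proof.* The linear part of the monodromy is irreducible. Indeed, on an invariant line each loop around $e_j$, and hence the loop around $\infty$, would act by $\pm1$. This contradicts the assumption on $\sum R_j$.

The translations in $\mathcal G$ form an invariant linear subspace of $E$, which is therefore $E$ or $0$. In the second case $\mathcal G$ has a faithful irreducible representation. So it is reductive, and its affine action has a fixed point. The corresponding solution is single-valued and of moderate growth, hence rational. ∎

**Lemma 4.** *Let $B(t)$ be a nonconstant $\mathfrak{sl}_2$-valued elliptic function with simple poles, whose residues have non-real eigenvalues. Let $\mathcal G$ be the Zariski closure of the monodromy group of $\dot\eta=B\eta$. If all orbits of $\mathcal G$ in the standard or in the adjoint representation have dimension at most one, then all values of $B$ are proportional.*

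*Proof.* The local monodromies at the poles are semisimple of infinite order. A Borel subgroup has two-dimensional orbits in both representations, so the identity component of $\mathcal G$ is a maximal torus. Elements of the normalizer outside the torus have finite order, so all local monodromies lie in the torus.

A generator of its Lie algebra therefore continues to a solution of $\dot h=[B,h]$ that is defined up to sign and is single-valued near each pole. The only integer exponent of this equation at a pole is $0$, so $h$ is holomorphic there. Thus $h$ is holomorphic on a compact covering of the elliptic curve, hence constant, and $[B,h]=0$. ∎

## 4. Euler equations on $so(4)$ and $so(5)$

We recall the solutions of the Euler top $\dot m_1=(p_2-p_3)m_2m_3$ (and cyclic permutations), where $V(p)\ne0$. For any distinct $e_i$ there is a phase curve
$$m_i^2=c_i^2(z-e_i),\qquad c_i^2=-\prod_{j\ne i}(p_i-p_j)^{-1}, \tag{4.1}$$
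on which
$$\dot z^2=4\prod_i(z-e_i),\qquad \frac{\dot m_i}{m_i}=\frac{\dot z}{2(z-e_i)}.$$
It is an elliptic curve with four punctures, where $m_i\sim\pm c_i/(t-t_0)$. It is a finite covering of the $z$-line, branched over the $e_i$. Passing between the curve and the $z$-line does not change the identity component of the closure of a monodromy group.

### 4.1. The case $n=4$

**Theorem 2.** *Let the $\lambda_{ij}$, $1\le i<j\le4$, be complex numbers. Assume that (2.2) has four independent rational integrals or, more generally, that $\delta\le2$ on $so(4,\mathbb C)$. Then $\mathcal M=0$ or $p=q$.*

*Proof.* By semicontinuity, the first assumption implies the second. By Lemma 2, applied to straight lines $M_s$, all monodromy orbits below have closures of dimension at most one.

Suppose that $\mathcal M\ne0$. With $m=(M_{23},M_{31},M_{12})$ and $y=(M_{14},M_{24},M_{34})$, the equations are
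$$\dot m=(pm)\times m+(qy)\times y,\qquad \dot y=(qy)\times m+(pm)\times y. \tag{4.2}$$

**Step 1.** *If $V(p)\ne0$, then $\mathcal M/V(p)=k(k+1)$ for an integer $k\ge1$.*

Take the curve (4.1) in the subspace $y=0$. The normal variational equation is the second equation in (4.2). In the variables $\xi_i=m_iy_i$ it reads
$$\frac{d\xi}{dz}=\sum_j\frac{\xi_j\,\mathbf r_j}{z-e_j},\qquad
R=(\mathbf r_1\,\mathbf r_2\,\mathbf r_3)=\frac12\begin{pmatrix}1&\frac{q_2-p_3}{p_3-p_1}&\frac{p_2-q_3}{p_1-p_2}\\[3pt]\frac{p_3-q_1}{p_2-p_3}&1&\frac{q_3-p_1}{p_1-p_2}\\[3pt]\frac{q_1-p_2}{p_2-p_3}&\frac{p_1-q_2}{p_3-p_1}&1\end{pmatrix}.$$
The columns lie in the plane $E=\{\sum\xi_i=0\}$, so $\sum\xi_i$ is conserved. The residues at the $e_j$ have eigenvalues $0,\frac12$ on $E$, and their sum is $R$.

The trace of $R$ is $\frac32$. By (2.3) and (2.4), the sum of its principal $2\times2$ minors is
$$\frac14\Big(3-\sum_{cyc}\frac{(p_1-q_2)(p_1-q_3)}{(p_1-p_2)(p_1-p_3)}\Big)=\frac14\Big(2-\frac{\mathcal M}{V(p)}\Big).$$
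Hence the eigenvalues $\nu$ of $R|_E$ satisfy
$$(2\nu-1)(2\nu-2)=\mathcal M/V(p).$$

Suppose that neither eigenvalue lies in $\frac12\mathbb Z$, and apply Lemma 3 on the affine plane $\sum\xi_i=1$. Two-dimensional orbits are excluded, so there is a rational solution. It has no finite poles, because the exponents at the $e_j$ are $0$ and $\frac12$. It is not constant, since that would give $\xi_j\mathbf r_j=0$ for all $j$. Its leading coefficient is therefore an eigenvector of $R|_E$ whose eigenvalue is its degree, an integer. This contradiction proves the claim.

**Step 2.** Put $a=\frac12(p+q)$, $b=\frac12(p-q)$ and $\Theta=\det(1,a,b^2)$. The permutations $(14)(23)$, $(13)(24)$ and $(12)(34)$ preserve $\mathcal M$. Together with the identity, they replace $p$ by the four triples $a+\epsilon b$, where $\epsilon_i=\pm1$ and $\epsilon_1\epsilon_2\epsilon_3=1$. By Step 1,
$$0\le V(a+\epsilon b)/\mathcal M\le\tfrac12\qquad\text{for all four }\epsilon. \tag{4.3}$$
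Each monomial of $V$ involves only two variables. Averaging over $\epsilon$, we get
$$\sum_\epsilon V(a+\epsilon b)=4\big(V(a)+\Theta\big),\qquad\text{while}\qquad \mathcal M=2\big(V(a)-\Theta\big).$$
Thus $(V(a)+\Theta)/(V(a)-\Theta)\in[0,1]$. It follows that $V(a)\ne0$ and
$$\theta:=\Theta/V(a)\in[-1,0].$$

**Step 3.** *The case $\theta<0$ is impossible.*

In the variables $u=m+y$, $v=m-y$, the system (4.2) is
$$\dot u=(au+bv)\times u,\qquad \dot v=(av+bu)\times v.$$
On $v=0$ it is the Euler top (4.1) with $a$ in place of $p$, and the normal variational equation is $\dot v=(bu)\times v$. By (2.3), the nonzero eigenvalues of its residues are
$$\pm\Big(-\sum b_i^2c_i^2\Big)^{1/2}=\pm\sqrt\theta ,$$
which are not real. By Lemma 4, all vectors $bu(t)$ are proportional. The functions $u_i(t)$ are linearly independent, so only one $b_i$ is nonzero, say $b_1$.

Now the subspace $v_2=v_3=0$ is invariant. For $v_1=1$ it carries the Zhukovskiy–Volterra gyrostat
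$$\dot u=\big(au+(b_1,0,0)\big)\times u.$$
A general phase curve is a smooth intersection of two quadrics. It is elliptic, and $u$ has four simple poles with the same residues as before. The normal variational equation is
$$\dot v_2=(a_3-a_1-b_1u_1)v_3,\qquad \dot v_3=(a_1-a_2+b_1u_1)v_2 ,$$
and its residues again have eigenvalues $\pm\sqrt\theta$. By Lemma 4 the two coefficients are proportional. This forces $a_2=a_3$, contrary to $V(a)\ne0$.

**Step 4.** Hence $\theta=0$, and all four ratios in (4.3) are equal to $\frac12$. Since $\Theta=0$ and $V(a)\neq0$, we can write $b_i^2=\kappa_0+\kappa_1a_i$.

Put $\sigma=a_1+a_2+a_3$. The coefficient of $\epsilon_1=\epsilon_2\epsilon_3$ in $V(a+\epsilon b)$ must vanish. It equals
$$(a_3-a_2)\big[b_1(3a_1-\sigma-\kappa_1)+2b_2b_3\big].$$
Multiplying the bracket by $b_1$ and permuting cyclically, we obtain
$$(\kappa_0+\kappa_1a_i)(3a_i-\sigma-\kappa_1)=-2b_1b_2b_3,\qquad i=1,2,3.$$
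A polynomial of degree at most two that takes the same value at three distinct points is constant. So $\kappa_1=\kappa_0=0$. Hence $b=0$, that is, $p=q$. ∎

### 4.2. The case $n=5$

**Theorem 3.** *Suppose that $\{1,2,3,4\}$ is of product type and that $\lambda_{i5}=\lambda_{i4}$ for $i=1,2,3$. Then $so(5,\mathbb C)$ has a six-dimensional adjoint orbit containing a point with $\delta>3$.*

*Proof.* In $\mathfrak a=so(4,\mathbb C)$ take the phase curve $\Gamma$ on which $y=m$ and $2m$ is the solution (4.1). Choose the $e_i$ so that $\det(1,p,e)\ne0$. Then
$$\sum m_i^2=\frac{\det(1,p,e)}{4V(p)}\ne0,\qquad M^2=-\Big(\sum m_i^2\Big)\mathrm{Id}\quad\text{on }\mathbb C^4 .$$
So $\Gamma$ lies in a six-dimensional orbit $\mathcal O$ of $SO(5,\mathbb C)$.

The complement $\mathfrak p$ of $\mathfrak a$, with coordinates $M_{i5}$, satisfies $[M,\mathfrak p]=\mathfrak p$. It is a symplectic subspace of $T_M\mathcal O$, and the normal variational equation preserves its symplectic form. By the Cayley transform, each vector of $\mathfrak p$ is tangent to a rational curve in $\mathcal O$. By Lemma 2, it suffices to find a monodromy orbit in $\mathfrak p$ with three-dimensional closure.

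Put $M_{i5}=m_i\phi_i$ for $i\le3$, $M_{45}=\varepsilon$ and $\ell_i=\lambda_{45}-p_i$. The normal variational equation is
$$\dot\varepsilon=0,\qquad \dot\phi_1=\frac{\dot m_1}{m_1}\Big(\frac{\phi_2+\phi_3}{2}-\phi_1\Big)+\ell_1\varepsilon\quad\text{(and cyclic permutations)}.$$
The solution $\varepsilon=0$, $\phi=\mathbf 1=(1,1,1)$ is, up to a factor, the Hamiltonian vector field of the integral $M_{45}$.

Set $\varepsilon=1$, and regard $\psi=\dot z\,\phi$ as an element of $E=\mathbb C^3/\mathbb C\mathbf 1$. Then
$$\frac{d\psi}{dz}=\sum_i\frac{R_i\psi}{z-e_i}+\ell,\qquad R_1\psi=\frac12\psi+\frac12\Big(\frac{\psi_2+\psi_3}{2}-\psi_1\Big)\mathbf E_1 ,$$
where $\mathbf E_i$ is the standard basis and $R_2,R_3$ are defined cyclically. The operator $R_i$ has eigenvalues $0,\frac12$ and kernel $\mathbb C\mathbf E_i$. Moreover, $\sum R_i=\frac34\mathrm{Id}$.

A rational solution would have no finite poles. Comparing leading terms shows that it would be $\psi=4z\ell+\psi^0$ with $\psi^0$ constant. Regularity at $e_1$ requires $\psi(e_1)\in\mathbb C\mathbf E_1$, that is,
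$$4e_1(p_3-p_2)+\psi^0_2-\psi^0_3=0 .$$
Adding the three cyclic relations gives $\det(1,p,e)=0$, a contradiction. By Lemma 3, the closure of the monodromy group induces all translations of $E$.

The elements that induce translations fix $\mathbf 1$ and act trivially on $\mathbf 1^\perp/\mathbf 1$, where $\mathbf 1^\perp=\{\varepsilon=0\}$. They form a subgroup of the three-dimensional Heisenberg group in $Sp(\mathfrak p)$, and this subgroup maps onto $E$. It contains commutators, hence the centre, so it is the whole Heisenberg group. This group acts transitively on the hyperplane $\varepsilon=1$. ∎

## 5. From quadruples to admissible patterns

### 5.1. Quadruples of product type

**Lemma 5.** *Let $\{1,2,3,4\}$ be of product type. If the four quadruples in $\{1,\dots,5\}$ that contain $5$ are of Manakov type, then $\lambda_{15}=\lambda_{25}=\lambda_{35}=\lambda_{45}$.*

*Proof.* Adding a constant to all $\lambda_{ij}$ does not change $\mathcal M$. So we may write
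$$\lambda_{45}=t_1+t_2+t_3,\qquad \lambda_{i5}=2t_i-\lambda_{45}\quad (i\le3).$$
By (2.4), the value of $\mathcal M$ for $\{1,2,3,5\}$ is
$$2\sum_{cyc}(p_3-p_2)\,(t_1^2+p_1t_1+t_2t_3).$$
The other three values are obtained by changing the signs of two of the $t_i$. All four vanish if and only if
$$\det(1,p,t^2)=0\qquad\text{and}\qquad pt+\hat t=0 .$$

If $t_1t_2t_3\ne0$, then $t_i^2=-t_1t_2t_3/p_i$. This is impossible, because $\det(1,p,1/p)=V(p)/(p_1p_2p_3)\ne0$. If one $t_i$ vanishes, then a second one vanishes by $pt+\hat t=0$, and the third by $\det(1,p,t^2)=0$. ∎

*Proof of (1)⇒(3) in Theorem 1.* By Lemma 1 and Theorem 2, every quadruple is of Manakov or product type. Suppose that a product quadruple $\{1,2,3,4\}$ is not a module. By Lemma 5, after relabelling, some quadruple $\{1,2,3,5\}$ is of product type. Then $\lambda_{i5}=\lambda_{i4}$ for $i\le3$, and Theorem 3 contradicts Lemma 1. ∎

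### 5.2. Quadruples of Manakov type

Formula (1.2) says that $\lambda_{ij}$ is the slope of the line through the points $(\alpha_i,\beta_i)$ and $(\alpha_j,\beta_j)$. The variety of such slopes was studied by Martin [Mar]. We use two consequences of (2.4).

**(a)** If $\lambda_{ik}=\lambda_{jk}=c$, then the quadruple $\{i,j,k,l\}$ has
$$\mathcal M=\pm(\lambda_{ij}-c)(\lambda_{il}-\lambda_{jl})(\lambda_{kl}-c).$$

**(b)** Let $P_1P_2P_3$ be a nondegenerate triangle whose sides have slopes $\lambda_{ij}$. The lines through the $P_i$ with slopes $\lambda_{i4}$ are concurrent in the projective plane if and only if $\mathcal M=0$.

To check (b), note that up to translation and homothety $P_i=(p_i,-\hat p_i)$. The determinant of the three lines is then $\det(1,q,pq+\hat p)$.

**Lemma 6.** *Assume that $|I|\ge2$, that all quadruples are of Manakov type, and that there is no module $J$ with $1<|J|<|I|$. Then the pattern has a splitting.*

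*Proof.* It suffices to find points $P_i=(\alpha_i,\beta_i)$, not all equal, such that $\beta_i-\beta_j=\lambda_{ij}(\alpha_i-\alpha_j)$ for all $i\ne j$. The parts of the splitting are then the sets of indices with the same point.

**Case 1: no triple carries three distinct values** (compare [Ga]). We show by induction on $|I|$, without using the assumption on modules, that the graph $\{ij:\lambda_{ij}\ne c\}$ is disconnected for some $c$. This gives a splitting with two parts. The case $|I|=2$ is clear.

Let $c$ have this property for $I\setminus\{l\}$. If some component is joined to $l$ only by the value $c$, we are done. Otherwise each component contains an index $i$ with $\lambda_{il}\ne c$. Comparing indices from different components, we see that all these values equal one number $c'$. If $\lambda_{il}=c'$ for all $i$, then $c'$ has the required property.

If not, some component contains $i,j$ with $\lambda_{ij}\ne c$, $\lambda_{il}=c'$ and $\lambda_{jl}=c$. Take $k$ in another component with $\lambda_{kl}=c'$. Then $\mathcal M\ne0$ by (a), a contradiction.

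**Case 2: $\lambda_{12},\lambda_{13},\lambda_{23}$ are distinct.** Choose a triangle $P_1P_2P_3$ with these slopes. By (b), each further index $w$ determines a point $P_w$ of the projective plane. Let $J\supset\{1,2,3\}$ be the set of indices with finite points. For $v\in J$, let $L_{vw}$ be the line through $P_v$ with slope $\lambda_{vw}$. We claim that
$$P_w\in L_{vw}\qquad(v\in J,\ w\ne v). \tag{5.1}$$
For $w\notin J$ this says that $\lambda_{vw}$ does not depend on $v\in J$. So (5.1) implies that $J$ is a module, hence $J=I$, and the lemma follows.

If $v$ or $w$ lies in $\{1,2,3\}$, then (5.1) holds by construction. Assume otherwise. Suppose that some side line $P_iP_j$ contains neither $P_v$ nor $P_w$. Then (b), applied to the triangle $P_iP_jP_v$, shows that $L_{vw}$ passes through $L_{iw}\cap L_{jw}=P_w$.

If there is no such side, one of the two points is a vertex and the other lies on the opposite side line. Since (5.1) is symmetric when both points are finite, we may assume that $P_v=P_1$ and that $P_w\ne P_3$ lies on the line $P_2P_3$. Then
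$$\lambda_{2v}=\lambda_{12},\qquad \lambda_{3v}=\lambda_{13},\qquad \lambda_{3w}=\lambda_{23},$$
and we must show that $\lambda_{vw}=\lambda_{1w}$.

Suppose not. Applying (a) to $(1,v,3,w)$ gives $\lambda_{1v}=\lambda_{13}$. Applying it to $(1,v,2,w)$ then gives $\lambda_{2w}=\lambda_{12}$. Hence $P_w=P_2$ and $\lambda_{1w}=\lambda_{12}=\lambda_{2v}$. Now all three factors in (a) for $(2,w,3,v)$ are nonzero, a contradiction. ∎

*Proof of (3)⇒(4) in Theorem 1.* Condition (3) passes to subsets. By induction on $|I|$, it is enough to find a splitting when $|I|\ge2$ and $I$ is not itself a product quadruple.

Suppose that there is a module $J$ with $1<|J|<|I|$. Choose $j\in J$ and put $I'=(I\setminus J)\cup\{j\}$. The set $I'$ is not a product quadruple: another element of $J$ would be joined to it by three distinct values, contrary to (3). So $I'$ has a splitting by induction, and we add $J$ to the part containing $j$.

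If there is no such module, then by (3) there are no product quadruples, and Lemma 6 applies. ∎

## 6. Integrability of admissible patterns

### 6.1. Commuting integrals

For an admissible pattern we define recursively a family $\mathcal F_I$ of homogeneous $K$-invariant polynomials. For $J\subset I$, let $x_J$ be the principal submatrix of $x\in\mathfrak{gl}_N$ formed by the blocks in $J$. If $|I|=1$, the family is empty.

*A splitting.* Let $A$ be the diagonal matrix equal to $\alpha_s$ on the blocks of $I_s$. Then $\mathcal F_I$ consists of the families $\mathcal F_{I_s}$, evaluated at $x_{I_s}$, and of the Manakov integrals. These are the coefficients of
$$\operatorname{tr}(x+\zeta A)^j-\operatorname{tr}(\zeta A)^j,\qquad j\ge1. \tag{6.1}$$

*A product quadruple.* Let $\mathfrak g_0=\mathfrak k$, and let $\mathfrak g_1,\mathfrak g_2,\mathfrak g_3$ consist of the blocks $\{23,14\}$, $\{13,24\}$, $\{12,34\}$ and their transposes. This is a $\mathbb Z_2\times\mathbb Z_2$-grading. For $x=x_1+x_2+x_3$ with $x_i\in\mathfrak g_i$, put
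$$L(w)=w_1x_1+w_2x_2+w_3x_3,\qquad w_i^2=\zeta-p_i. \tag{6.2}$$
Lax matrices of this shape are familiar from elliptic tops [RS, GS]. By the grading, $\operatorname{tr}L^j$ is a polynomial in $\zeta$, multiplied by $w_1w_2w_3$ when $j$ is odd. The family $\mathcal F_I$ consists of the coefficients of these polynomials.

Finally, choose $A'\in\mathfrak g$ with simple spectrum in $\mathbb C^N$. Let $\mathcal F'$ be the family of coefficients (6.1) with $A'$ in place of $A$. All the polynomials introduced are real on $\mathfrak g$, up to a factor $\sqrt{-1}$.

**Theorem 4.** *For an admissible pattern, the functions $f(x)$, $f\in\mathcal F_I$, and $f'(\Phi)$, $f'\in\mathcal F'$, commute on $T^*Q$. Their linear span contains $H_\lambda$, and $\dim Q$ of them are independent.*

*Proof of the first two assertions.* The coefficients (6.1) commute on $\mathfrak{gl}_N$, and the functions of $\mathcal F'$ commute on $\mathfrak g$, by the argument shift method [MF]. Functions of $\Phi$ commute with $G$-invariant functions.

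For $\mathbb K=\mathbb R,\mathbb H$, the algebra $\mathfrak g^{\mathbb C}$ is the fixed set of an involution of $\mathfrak{gl}_N$ that sends $A$ to $-A$. The coefficients (6.1) of odd degree in $x$ vanish on it. Those of even degree are invariant under the involution, so their restrictions commute.

The Manakov integrals are invariant under the centralizer of $A$, so they commute with all functions of the $x_{I_s}$. Functions of different $x_{I_s}$ commute with each other.

It remains to consider (6.2). For $K$-invariant functions on $\mathfrak v$ define
$$\{f,h\}_\zeta=\sum_{cyc}(\zeta-p_3)\big\langle x_3,[\nabla_1f,\nabla_2h]+[\nabla_2f,\nabla_1h]\big\rangle .$$
This is linear in $\zeta$, with leading coefficient $-\{f,h\}$. For $f=\operatorname{tr}L(w)^j$ we have $\nabla_if=w_iY_i$, where $Y=Y_0+Y_1+Y_2+Y_3\in\mathfrak g^{\mathbb C}$ commutes with $L$. Writing $L_i=w_ix_i$, we get
$$\{f,h\}_\zeta=\sum_{cyc}w_1w_3\big\langle[L_3,Y_1]+[L_1,Y_3],\nabla_2h\big\rangle=-w_1w_2w_3\langle[x,Y_0],\nabla h\rangle=0,$$
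because $h$ is $K$-invariant. If $h$ is such a trace for another value $\zeta'$, then $\{f,h\}_\zeta=\{f,h\}_{\zeta'}=0$. Hence $\{f,h\}=0$.

For a product quadruple, $\operatorname{tr}L^2=\zeta\operatorname{tr}x^2-\sum p_i\operatorname{tr}x_i^2$. For a splitting, let $x_{[st]}$ denote the block of $x$ formed by $I_s\times I_t$. The coefficient of $\zeta^{j-2}$ in (6.1) is
$$j\sum_{s<t}\frac{\alpha_s^{j-1}-\alpha_t^{j-1}}{\alpha_s-\alpha_t}\operatorname{tr}(x_{[st]}x_{[ts]})+\binom j2\sum_s\alpha_s^{j-2}\operatorname{tr}x_{I_s}^2 .$$
Write $\beta_s$ as a polynomial in $\alpha_s$. By induction, both $\operatorname{tr}x^2$ and $H_\lambda$ lie in the span of $\mathcal F_I$ on $\mathfrak v$. ∎

### 6.2. Completeness

Below, $S$ is a smooth irreducible variety, which we shrink when necessary, and $d$ is the differential along $S$. We call a set of nilpotent matrices *isotropic* if $y^*\omega_{\mathcal O}=0$ for every morphism $y$ from such an $S$ to the intersection of this set with a conjugacy class $\mathcal O$.

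The following fact is standard (compare [CG, Section 3.3]). Let $y\colon S\to\mathcal O$, and let $\gamma$ be a local holomorphic family of matrices such that $\gamma^{-1}y\gamma$ is strictly upper triangular. Then
$$d\operatorname{tr}(y\,d\gamma\,\gamma^{-1})=y^*\omega_{\mathcal O}. \tag{6.3}$$
To see this, write $y=\gamma_1y_0\gamma_1^{-1}$ with $y_0$ constant and strictly upper triangular, and put $\gamma=\gamma_1\gamma_2$. The one-form in (6.3) equals
$$\operatorname{tr}(y_0\gamma_1^{-1}d\gamma_1)+\operatorname{tr}(y_0\,d\gamma_2\,\gamma_2^{-1}).$$
The second term depends only on the flag defined by $\gamma_2$. On a dense open set these flags lie in one Schubert cell. There we may take $\gamma_2$ to be an upper triangular matrix times a constant one, so the second term vanishes.

**Lemma 7.** *Let $A$ be diagonal, and let $x_{[s]}$ be the diagonal blocks of $x$ with respect to the eigenspaces of $A$. If all the polynomials (6.1) vanish at $x$, then $x$ and the $x_{[s]}$ are nilpotent. For a family of such matrices with $x\in\mathcal O$ and $x_{[s]}\in\mathcal O_s$,*
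$$x^*\omega_{\mathcal O}=\sum_s x_{[s]}^*\omega_{\mathcal O_s}.$$

*Proof.* The matrices $x+\zeta A$ and $\zeta A$ have the same characteristic polynomial. So $x+\zeta A$ has an invariant full flag over the field $\mathbb C(S)(\zeta)$, with the eigenvalues ordered block by block. The indeterminacy locus of this flag has codimension at least two. After shrinking $S$, the flag is regular on $S\times\mathbb{CP}^1$.

Represent the flag locally by a matrix $\gamma$, and put
$$\Omega(\zeta)=d\operatorname{tr}\big((x+\zeta A)\,d\gamma\,\gamma^{-1}\big).$$
Multiplying $\gamma$ on the right by an upper triangular matrix changes the one-form by a closed form. So $\Omega(\zeta)$ is well defined and holomorphic for $\zeta\in\mathbb C$. By (6.3), $\Omega(0)=x^*\omega_{\mathcal O}$.

Near $\zeta=\infty$ there is a holomorphic matrix $U=1+u/\zeta+\dots$, with $u$ off-diagonal, such that
$$U^{-1}(x+\zeta A)U=\zeta A+\operatorname{diag}(x_{[s]})+O(1/\zeta)$$
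is block-diagonal. We can take $\gamma=Uh$ with $h=\operatorname{diag}(h_s)$ holomorphic at infinity. At $\zeta=\infty$ the matrices $h_s^{-1}x_{[s]}h_s$ are strictly upper triangular. Since $\operatorname{tr}(A\,du)=0$, the one-form equals
$$\zeta\operatorname{tr}(A\,dh\,h^{-1})+\sum_s\operatorname{tr}(x_{[s]}\,dh_s\,h_s^{-1})+O(1/\zeta).$$
The first term is closed. Thus $\Omega$ is holomorphic at infinity, and $\Omega(\infty)=\sum x_{[s]}^*\omega_{\mathcal O_s}$ by (6.3). By Liouville's theorem, $\Omega(0)=\Omega(\infty)$. ∎

**Lemma 8.** *The set of matrices $x=x_1+x_2+x_3\in\mathfrak{gl}_N$ for which all the matrices (6.2) are nilpotent is isotropic.*

*Proof.* The equations $w_i^2=\zeta-p_i$ define an elliptic curve $\mathcal E$ with four points at infinity, at which $w_1$ has simple poles. The even sign changes of $w$ permute these points transitively and preserve the holomorphic form $\varpi=d\zeta/(w_1w_2w_3)$. They act on $L$ by conjugation with constant block-diagonal matrices. At one of the four points $L/w_1=x$, so $x$ is nilpotent.

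Let $x\colon S\to\mathcal O$ be a family in our set. As in Lemma 7, choose a flag, regular on $S\times\mathcal E$, in which $L$ is strictly triangular. Put
$$\Omega(w)=d\operatorname{tr}\big(L(w)\,d\gamma\,\gamma^{-1}\big).$$
This is holomorphic on the affine part of $\mathcal E$ and has at most simple poles at infinity.

For each fixed $w$, the conjugacy class of $L(w)$ is constant on a dense open subset of $S$. So (6.3) shows that $\Omega$ is invariant under the even sign changes. The four residues of $\Omega\,\varpi$ are therefore equal, and their sum is zero. By (6.3), one of them is a nonzero multiple of $x^*\omega_{\mathcal O}$. ∎

*End of the proof of Theorem 4.* By Lemmas 7 and 8 and induction, the zero set of $\mathcal F_I$ in $\mathfrak v^{\mathbb C}$ consists of nilpotent matrices and is isotropic. Lemma 7, with blocks of size one, gives the same for $\mathcal F'$.

There are finitely many nilpotent classes. By (2.1), the common zero set in $X$ of all the functions of Theorem 4 is isotropic for $\omega$. So its dimension is at most $\dim Q$. It is nonempty, since it contains the zero section.

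Every nonempty fibre of a morphism from the irreducible variety $X$ has dimension at least that of the general fibre. Since $\dim X=2\dim Q$, at least $\dim Q$ of our functions are independent. ∎

This proves (4)⇒(2) and completes the proof of Theorem 1.

**Remark** (magnetic flows). A $K$-invariant element $\eta\in\mathfrak k$ defines an invariant magnetic field on $Q$, with phase space $G\times_K(\eta+\mathfrak v)$. Suppose that the admissible pattern has no product quadruples. Then the integrals of Theorem 4 commute on this space too, since the commutativity argument for (6.1) holds on all of $\mathfrak g$. Their leading terms in momenta do not depend on $\eta$. Hence the magnetic geodesic flow is also Liouville integrable.
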